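\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Hg}{\mathbf{H}_{\mathrm{glob}}}
\newcommand{\Hl}{\mathbf{H}_{\mathrm{loc}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\loc}{loc}
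\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\height}{ht}

\title{Finite generation of Mordell--Weil groups of hyperelliptic Jacobians in the $2$-cyclotomic tower}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $J$ be the Jacobian of a curve $y^2=f(x)$, where $f$ is monic of degree $2g+1$ and has odd discriminant, over a number field $K$ in which $2$ is unramified. We show that $J(K(\mu_{2^\infty}))$ is finitely generated, as conjectured by Mazur, whenever $f$ satisfies an explicit condition modulo $4$. No assumption is made on modularity, on the rank or on Selmer groups. For $K=\Q$ we combine the method with orbit counting and prove finite generation for a proportion of all such $f$ that tends to $100\%$ as $g\to\infty$. The main ingredient is a formula for the $2$-adic descent maps of the quadratic twists of $J$ that occur in the tower.
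\end{abstract}

\tableofcontents

\section{Introduction}

Mazur \cite{Maz} conjectured that the points of an abelian variety over the cyclotomic $\Z_p$-extension of a number field form a finitely generated group. He proved this when the variety has good ordinary reduction above $p$ and its $p^\infty$-Selmer group is finite. For quotients of modular Jacobians over abelian number fields, it follows from work of Kato \cite{Kat} and Rohrlich \cite{Roh}. At good supersingular primes the rank can be bounded once suitable signed Selmer groups are known to be cotorsion; see \cite{Kob}, \cite{Spr} for elliptic curves and \cite{LP} for higher dimensions. Each of these results needs a global input, either an automorphic form or a bound on a Selmer group. We refer to \cite{SV} for a recent discussion of the conjecture and its relatives.

\subsection{Statement of results}\label{ss:results}

In this paper we prove cases of the conjecture for $p=2$ in which the only hypothesis is a congruence. Let $K$ be a number field in which $2$ is unramified, let $g\geq1$ and put $n=2g+1$. Let $f\in\cO_K[x]$ be monic of degree $n$ and of \emph{odd discriminant}, meaning that its discriminant is prime to $2$. Write $C$ for the smooth projective curve $y^2=f(x)$ and $J$ for its Jacobian. Set
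\[
A=(\cO_K\otimes\Z_2)[x]/(f),\qquad \kappa=A/2A,
\]
and let $\theta$ be the class of $x$. Then $\kappa$ is a product of finite fields, with trace map $\Tr\colon\kappa\to\F_2$. There is a unique $\eta\in\kappa$ such that $f'(\theta)$ is congruent modulo $4$ to a square times $1+2\eta$. We define two $\F_2$-subspaces of $\kappa$:
\begin{align*}
V&=\{q(\theta)^2/f'(\theta)\mid q\in(\cO_K/2)[x],\ \deg q<g\},\\
\cK_f&=\{v\in V\mid \Tr\big((\eta+\eta^2)v^{2^m}\big)=0\text{ for all }m\geq0\}.
\end{align*}
They depend only on $f$ modulo $4$, and $\dim V=g[K:\Q]$.

\begin{theorem}\label{thm:criterion}
If $\cK_f=0$, then $J(K(\mu_{2^\infty}))$ is finitely generated.
\end{theorem}

The hypothesis is a finite computation in linear algebra. Here is an example.

\begin{corollary}[Proposition \ref{prop:example}]\label{cor:example}
Let $K$ be a number field of odd degree in which $2$ is inert, and let $a\in\cO_K$ generate a normal basis of $\cO_K/2$ over $\F_2$. If $n\in\{3,5\}$ and $f\equiv x^n+2ax+1\pmod 4$, then $J(K(\mu_{2^\infty}))$ is finitely generated.
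\end{corollary}

The field $K$ need not be Galois or totally real, so the elliptic curves and abelian surfaces in this corollary are in general not known to be modular.

Our second main theorem concerns $K=\Q$. Order the polynomials $f=x^n+c_1x^{n-1}+\dots+c_n\in\Z[x]$ by the height $\height(f)=\max_i|c_i|^{1/i}$. Let $\mathcal F_g$ be the set of those with odd discriminant; it has density $1/2$.

\begin{theorem}\label{thm:density}
Mazur's conjecture at $2$ holds for most members of $\mathcal F_g$ when $g$ is large. That is,
\[
\lim_{g\to\infty}\ \liminf_{X\to\infty}\
\frac{\#\{f\in\mathcal F_g\mid \height(f)<X,\ J(\Q(\mu_{2^\infty}))\text{ is finitely generated}\}}{\#\{f\in\mathcal F_g\mid\height(f)<X\}}=1 .
\]
\end{theorem}

For $g\geq2$, $100\%$ of these Jacobians have geometric endomorphism ring $\Z$ \cite{Zar}, so the results of Kato and Rohrlich do not apply to them. Both theorems give cases of the conjecture of Parshin and Zarhin \cite{ZP} on points of curves over cyclotomic towers (Corollary \ref{cor:points}). We do not treat odd primes $p$ or even discriminants, and our proof does not bound the layer at which the rank stabilizes.

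\subsection{Methods}

The rank of $J$ can grow at the $j$-th step of the tower only through one of two quadratic twists. We rule this out for large $j$ in three steps.

In Step (1) we show that a point of infinite order on such a twist gives a local class that comes from a module $N$ over $\F_2[[T]]$. The module $N$ is independent of $j$, and all we need to know about it is that it is isotropic for the local Tate pairing.

In Step (2) we compute the local descent map at $2$, using Coleman's norm operator \cite{Col} modulo $4$. Put $e=2^j$. The answer lives modulo $T^e$ and is a perturbation of a fixed isotropic module $\cL$. The successive terms of the perturbation have orders
\[
T^{e/2},\ T^{3e/4},\ T^{7e/8},\ \dots
\]
and their coefficients are the Frobenius conjugates of a single matrix, which records the differences of the roots of $f$ modulo $4$.

In Step (3) we compare the two. Because $N$ does not move with $j$, it can meet infinitely many of the perturbed modules only if some vector of $N\cap\cL$ is isotropic for every term of the perturbation. The leading coefficient of that vector lies in $\cK_f$.

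The description of Selmer groups as intersections of isotropic subspaces is used systematically by Poonen and Rains \cite{PR}. That the local conditions at a non-ordinary prime vary with the layer is central to \cite{Kob}, \cite{Spr} and to Berger's theorem on universal norms \cite{Ber}. Here the variation takes the place of a cotorsion hypothesis.

For Theorem \ref{thm:density} we show that $\cK_f$ usually has large codimension in $V$, and that unbounded rank forces a nontrivial class in $\HH^1(\Q,J[2])$ whose restriction at $2$ is controlled by $\cK_f$. We bound the number of such classes by the method of Bhargava and Gross \cite{BG}, in the spirit of its application by Poonen and Stoll \cite{PS}. Our classes need not be Selmer classes, so non-split orthogonal groups occur and we include the counting argument.

\subsection{Organization}

In \S\ref{s:setup} we introduce the tower and the descent map. Step (2) is carried out in \S\ref{s:local}, and Steps (1) and (3) in \S\ref{s:global}. In \S\ref{s:counting} we count orbits. We prove the two main theorems in \S\ref{s:proof} and give applications in \S\ref{s:applications}.

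\subsection{Notation and conventions}

If $R$ is a finite \'etale $\Z_2$-algebra, we write $F$ for its Frobenius automorphism and $[c]$ for the Teichm\"uller lift of $c\in R/2R$. On polynomials and power series, $F$ acts on the coefficients only. We write $\omega$ for the number of simple factors of $\kappa$.

We set $\Lambda=\Z_2[[T]]$ and $\Omega=\F_2[[T]]$. An element of a free $\Omega$-module is \emph{primitive} if it is not divisible by $T$. When an index $j$ is in use, $e$ always means $2^j$.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|}
\hline
Symbol & Meaning & Introduced in\\
\hline
$t_j,\ K_j$ & Uniformizer and field at the $j$-th layer & \S\ref{ss:tower}\\
$J_j$ & Quadratic twist of $J$ by $t_j$ & \S\ref{ss:tower}\\
$U$ & Model for the local square classes & \S\ref{ss:squares}\\
$\cL,\ E_m,\ D_j$ & Local condition and its perturbation & \S\ref{ss:image}\\
$N$ & Isotropic module of global origin & \S\ref{ss:N}\\
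\hline
\end{tabular}
\caption{Main notation}
\end{table}

\section{Setup}\label{s:setup}

\subsection{The cyclotomic tower}\label{ss:tower}

Choose roots of unity $\zeta_j$ of order $2^{j+2}$ with $\zeta_{j+1}^2=\zeta_j$. Put $t_j=2-\zeta_j-\zeta_j^{-1}$ and $K_j=K(t_j)$. The fields $K_j$ are the layers of the cyclotomic $\Z_2$-extension of $K$. Every prime above $2$ is totally ramified in $K_j/K$, with uniformizer $t_j$. We have $t_0=2$ and $K_{j+1}=K_j(\sqrt{t_j})$. The automorphism $\gamma\colon\zeta_j\mapsto\zeta_j^5$ generates the Galois group $\Gamma$ of the tower, and we identify $\Z_2[[\Gamma]]$ with $\Lambda$ by $T=\gamma-1$.

In the variable $t=2-z-z^{-1}$, the maps $z\mapsto z^2$, $z\mapsto-z$ and $z\mapsto z^5$ become
\[
\varphi(t)=4t-t^2,\qquad\sigma(t)=4-t,\qquad\gamma(t)=t(5-5t+t^2)^2 .
\]
Thus $\gamma$ commutes with $\varphi$ and $\sigma$. Moreover $t_j=\varphi(t_{j+1})$, and $\sigma(t_{j+1})$ is the conjugate of $t_{j+1}$ over $K_j$. In particular the $t_j$ are compatible under norms, and by induction
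\begin{equation}\label{eq:two}
t_j^{\,e}\equiv2\pmod4 .
\end{equation}

Let $J_j/K_j$ be the quadratic twist of $J$ by $t_j$. We call $f$ \emph{exceptional} if $J_j(K_j)$ is infinite for infinitely many $j$. Put $f^-(x)=-f(-x)$, which defines the twist of $C$ by $-1$. The substitution $x\mapsto-x$ identifies $\cK_{f^-}$ with $\cK_f$.

\begin{lemma}\label{lem:reduction}
If neither $f$ nor $f^-$ is exceptional, then $J(K(\mu_{2^\infty}))$ is finitely generated.
\end{lemma}
\begin{proof}
We have $K(\zeta_j)=K_j(\sqrt{-1})$ and $K(\zeta_{j+1})=K_j(\sqrt{-1},\sqrt{t_j})$. So $\rk J(K(\zeta_{j+1}))-\rk J(K(\zeta_j))$ is the sum of the ranks over $K_j$ of the twists of $J$ by $t_j$ and $-t_j$. Hence the rank is constant from some $j$ onwards. The torsion subgroup of $J(K(\mu_{2^\infty}))$ is finite by Ribet's theorem \cite{Rib}, say of order $d$. Any $P\in J(K(\mu_{2^\infty}))$ has a nonzero multiple in $J(K(\zeta_j))$, so it differs from its conjugates over $K(\zeta_j)$ by torsion points. Therefore $dP\in J(K(\zeta_j))$, and the lemma follows.
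\end{proof}

\subsection{The descent map}\label{ss:descent}

We recall some standard facts on $2$-descent \cite{Sch}. Let $k$ be a field containing $K$ and let $L_k=k[x]/(f)$. The module $J[2]$ is the kernel of the norm map $\mathrm{Res}_{L_k/k}\mu_2\to\mu_2$, and the Weil pairing is the restriction of the standard pairing. Since $n$ is odd, this gives
\[
\HH^1(k,J[2])=\ker\big(L_k^\times/L_k^{\times2}\to k^\times/k^{\times2}\big).
\]
Corestriction corresponds to the norm. If $k$ is local, the Tate pairing is the sum of the Hilbert symbols of the factors of $L_k$, which we regard as $\F_2$-valued.

For $d\in k^\times$, the Jacobian of $dy^2=f(x)$ has the same $2$-torsion as $J$, so its $k$-points have a descent map $\delta$ to $\HH^1(k,J[2])$. The component of $\delta((x_0,y_0)-\infty)$ at a root $\theta$ is represented by whichever of
\begin{equation}\label{eq:descent}
d(x_0-\theta),\qquad \frac{f(x)}{x-\theta}\Big|_{x=x_0}
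\end{equation}
is nonzero. The map $\delta$ takes traces to norms, and over a local field its image is isotropic.

\section{The local conditions at $2$}\label{s:local}

Fix an integer $j_0$. We call $j\geq1$ \emph{admissible} if $j\equiv j_0$ modulo the order of $F$ on $A$.

\subsection{Square classes in the tower}\label{ss:squares}

Let $U=t\kappa[[t^2]]$ be the group of odd power series over $\kappa$. Since $\gamma(t)\equiv t(1+t^2+t^4)\pmod2$, the group $\Gamma$ acts on $U$, and $T(ct^k)=ct^{k+2}+\cdots$ for odd $k$. So $U$ is a free $\Omega$-module and $T^iU=t^{2i}U$. Write $\lead\colon U/TU\xrightarrow{\sim}\kappa$ for the coefficient of $t$.

Let $A_j=A\otimes\Z_2[t_j]$ and let $H_j$ be the group of square classes of $A_j[1/2]^\times$. Let $U_j$ be the quotient of $H_j$ by the subgroup generated by $1+4A_j$ and by the elements all of whose components are $1$ or $t_j$. This subgroup has order $4^\omega$ and is killed by $T$. The unit filtration on $U_j$ has one graded piece $\kappa$ for each odd $k<2e$, represented by the elements $1+[c]t_j^k$.

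For $h\in A[[t]]^\times$ with reduction $\bar h$, put
\[
\partial h=t\bar h'/\bar h,\qquad \ell(h)=\partial h+(\partial h)^2,\qquad\text{so that}\quad\partial h=\sum_{m\geq0}\ell(h)^{2^m}.
\]
If $h_0$ and $h_1$ are the even and odd parts of $\bar h$, then $\ell(h)=h_0h_1/\bar h^2\in U$. The map $\ell$ is $\Gamma$-equivariant, because $\gamma(t)/t$ is a square, and $\ell(1+ct^k)=ct^k+O(t^{3k})$ for odd $k$. It therefore induces an isomorphism from $\kappa[[t]]^\times$ modulo squares onto $U$.

Define a second homomorphism $\varepsilon\colon A[[t]]^\times\to\kappa[[t]]$ by
\begin{equation}\label{eq:epsilon}
h(t)h(-t)\equiv h^F(-t^2)\big(1+2\varepsilon(h)^2\big)\pmod4 .
\end{equation}
This makes sense because $h(t)h(-t)$ and $h^F(-t^2)$ are even series that agree modulo $2$. We have $\varepsilon(1+2y)=\bar y$. In particular $\varepsilon(-1)=1$ and $\varepsilon(f'(\theta))=\eta$. Note that every element of $\kappa[[t]]$ is uniquely of the form $c+\sum_{m\geq0}u_m^{2^m}$ with $c\in\kappa$ and $u_m\in U$.

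\begin{lemma}\label{lem:squares}
There are $\Omega$-linear isomorphisms $s_j\colon U/T^eU\to U_j$ for $j\geq0$, compatible with the norm maps, with the following properties.
\begin{enumerate}
\item $s_0(u)$ is the class of $1+2\lead(u)^{2^{j_0}}$.
\item If $j$ is admissible, $h\in A[[t]]^\times$ and $\varepsilon(h)=c+\sum_m u_m^{2^m}$, then the class of $h(t_j)$ is
\[
s_j\Big(\ell(h)+\sum_{m<j}t^{2e-e/2^m}u_m+c^{1/e}t^{2e-1}\Big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathcal C$ be the group of $h$ modulo $4$ with $\varepsilon(h)=0$. Since $\varepsilon(1+2y)=\bar y$, reduction maps $\mathcal C$ isomorphically onto $\kappa[[t]]^\times$. The condition defining $\mathcal C$ can be written as $h\cdot(h\circ\sigma)\equiv h^F\circ\varphi\pmod4$. So $\mathcal C$ is stable under $\Gamma$ and $F$, and the maps
\[
s_j(\ell(h))=h^{F^{j_0-j}}(t_j)\qquad(h\in\mathcal C)
\]
are $\Gamma$-equivariant and compatible with norms. They kill $T^eU=(\gamma^e-1)U$. For odd $k$ the series $1+[c]t^k$ lies in $\mathcal C$. Hence $s_j$ is an isomorphism on graded pieces, and Part 1 holds.

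For Part 2, write $h$ modulo $4$ as the product of an element of $\mathcal C$ and $1+2\varepsilon(h)$. The first factor contributes $s_j(\ell(h))$. The map $y\mapsto1+y$ from $2A_j/4A_j$ to $U_j$ is additive, so we may treat each monomial $bt^l$ of $\varepsilon(h)$ separately. Those with $l\geq e$ contribute nothing to either side. If $l<e$, write $e-l=2^mi$ with $i$ odd. For $1\leq k\leq e/2$ and $a\in A$, the identity
\[
(1+2at_j^{-k})^2=1+4at_j^{-k}+4a^2t_j^{-2k}
\]
shows that $1+4a^2t_j^{-2k}$ and $1+4at_j^{-k}$ have the same class. Using this $m$ times, together with \eqref{eq:two}, we find that in $U_j$
\[
1+2[b]t_j^l=1+4[b]t_j^{-2^mi}=1+4[b^{2^{-m}}]t_j^{-i}=1+[b^{2^{-m}}]t_j^{2e-i}=s_j\big(b^{2^{-m}}t^{2e-i}\big).
\]
If $l>0$, then $m<j$, the integer $l/2^m$ is odd, and $2e-i=2e-e/2^m+l/2^m$. If $l=0$, then $m=j$ and $i=1$. In both cases we obtain the stated term.
\end{proof}

Let $m<j$ and $a=e/2^m$. Since $(\gamma(t)/t)^{2e-a}\equiv1$ modulo $(2,t^a)$, multiplication by $t^{2e-a}$ commutes with $\Gamma$ on $tF_2$-coefficient odd series modulo $t^{2e}$, that is, on $t\F_2[[t^2]]/t^{2e+1}\F_2[[t^2]]$. This module is free of rank one over $\Omega/T^e$. So there is an element
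\begin{equation}\label{eq:mu}
\mu_{j,m}\in T^{\,e-e/2^{m+1}}\,\Omega^\times
\end{equation}
that acts on it, and hence on $U/T^eU$, as multiplication by $t^{2e-e/2^m}$.

\subsection{The Hilbert pairing}

Write $(\,,\,)$ for the sum of the Hilbert symbols on $H_j$, and $\lambda\mapsto\lambda^*$ for the involution of $\Omega$ that inverts $\gamma$. On the inverse limit of the $H_j$ under norms, put
\[
\langle z,z'\rangle=\varprojlim_j\sum_{i\bmod e}(z_j,\gamma^iz'_j)\gamma^i\in\Omega .
\]
This pairing is linear in $z$, and $\langle z',z\rangle=\langle z,z'\rangle^*$. Lemma \ref{lem:squares} gives a surjection $\varprojlim H_j\to U$ whose kernel is killed by $T$. As $\Omega$ is a domain, the pairing descends to $U$.

\begin{lemma}\label{lem:pairing}
Let $u,u'\in U$.
\begin{enumerate}
\item $\langle u,u'\rangle\equiv\Tr(\lead(u)\lead(u'))\pmod T$.
\item If $s_j(u)$ and $s_j(u')$ lift to a $\Gamma$-stable isotropic subgroup of $H_j$, then $T^2\langle u,u'\rangle\in T^e\Omega$.
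\end{enumerate}
\end{lemma}
\begin{proof}
Since the $t_j$ are compatible under norms, $u$ and $u'$ lift to systems of unit classes. Part 1 then follows from Lemma \ref{lem:squares} and the formula $(1+2a,1+2b)=\Tr(\bar a\bar b)$ for an unramified extension of $\Q_2$. To verify this formula we may assume that $\bar a\neq0$. The norm of $1+y(1+\sqrt{1+2a})$ is $1+2(y-ay^2)$, and $\bar b$ has the form $\bar y+\bar a\bar y^2$ exactly when $\Tr(\bar a\bar b)=0$. Part 2 holds because $T$ kills the kernel of $H_j\to U_j$.
\end{proof}

\subsection{The image of the descent map}\label{ss:image}

Let $\delta_j\colon J_j(K_j\otimes\Q_2)\to H_j\to U/T^eU$ be the descent map followed by $s_j^{-1}$. An $\F_2$-linear endomorphism of $\kappa$ acts $\Omega$-linearly on $U$ through the coefficients. Put $\rho=g[K:\Q]$.

\begin{proposition}\label{prop:local}
There are elements $w_1,\dots,w_\rho\in U$ and $\F_2$-linear maps $E_m\colon\kappa\to\kappa$ for $m\geq0$ with the following properties.
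\begin{enumerate}
\item The elements $\lead(w_i)$ form a basis of $V$.
\item For each admissible $j$ there are points $P_{j,i}\in J_j(K_j\otimes\Q_2)$ such that
\[
\delta_j(P_{j,i})\equiv w_i+D_jw_i\pmod{T^{e-1}U},\qquad\text{where }D_j=\sum_{m<j}\mu_{j,m}E_m .
\]
\item For all $v\in\kappa$ we have $\Tr(v\,E_mv)+\Tr(v\,E_{m+1}v)=\Tr\big((\eta+\eta^2)v^{2^{m+2}}\big)$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may treat each prime of $K$ above $2$ separately. Let $k$ be its residue field, and let $\cO'$ be the ring of integers of a finite unramified extension of the completion over which $f$ splits. In this proof $\alpha,\beta,\theta$ range over the roots of $f$ in $\cO'$. We view elements of $A$ as Galois-equivariant functions of $\theta$. The maps $\partial$, $\ell$ and $\varepsilon$ can be computed one root at a time.

\emph{One point.} Let $x=x_\alpha(t)\in\cO'[[t]]$ be the solution of $f(x)=t$ with $x(0)=\alpha$. Put
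\[
\xi(x)=\frac{f(x)^2+f^F(x^2)}{2f'(x)^2}.
\]
The numerator is divisible by $2$. By the uniqueness in Hensel's lemma, we have modulo $4$
\[
x(-t)\equiv x+2f(x)/f'(x),\qquad x^F(-t^2)\equiv x^2+2\xi(x),\qquad\theta^F\equiv\theta^2+2\xi(\theta).
\]
It follows that in $(\cO'/4)((t))$
\begin{equation}\label{eq:lambda}
\frac{(x(t)-\theta)(x(-t)-\theta)}{x^F(-t^2)-\theta^F}=1+2\lambda_\theta(x),\qquad
\lambda_\theta=\frac{(x+\theta)(\theta+f/f')+\xi(x)+\xi(\theta)}{(x+\theta)^2}.
\end{equation}
Here $\lambda_\theta$ is a rational function over the residue field of $\cO'$. It does not depend on $\alpha$, and it is regular at infinity.

The product over $\theta$ of the left sides of \eqref{eq:lambda} is $t(-t)/(-t^2)=1$, so $\sum_\theta\lambda_\theta=0$. Hence $\lambda_\theta$ is regular at $x=\theta$, and $\lambda_\theta f'^2$ is a polynomial of degree at most $4g$. The left side of \eqref{eq:lambda} is even in $t$, so $\lambda_\theta$ has derivative zero and is a square. Lagrange interpolation of the polynomial $\sqrt{\lambda_\theta}\,f'$, which has degree less than $n$, gives
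\begin{equation}\label{eq:lagrange}
\sqrt{\lambda_\theta}=\sum_\beta E_{\theta\beta}\,\frac{f(x)}{f'(x)(x-\beta)},\qquad E_{\theta\beta}=\sqrt{\lambda_\theta(\beta)} .
\end{equation}
Taking $\alpha=\beta$ and $t=0$ in \eqref{eq:lambda} shows that $E_{\theta\beta}=\varepsilon(\beta-\theta)$ for $\theta\neq\beta$. Together with $\sum_\theta E_{\theta\beta}=0$, this gives
\begin{equation}\label{eq:E}
E_{\beta\beta}=\varepsilon(f'(\beta))=\eta(\beta),\qquad E_{\theta\beta}+E_{\beta\theta}=\varepsilon(-1)=1\quad(\theta\neq\beta).
\end{equation}
Let $E_m$ be the matrix with entries $E_{\theta\beta}^{2^{-m}}$. It is Galois-equivariant, so it acts on $\kappa$. By \eqref{eq:E}, the difference $\Tr(vE_mv)-\Tr(\eta^{2^{-m}}v^2)$ is independent of $m$. This proves Part 3.

Define units $u_{\alpha\theta}=x_\alpha-\theta$ for $\theta\neq\alpha$ and $u_{\alpha\alpha}=(x_\alpha-\alpha)/t$. The fraction in \eqref{eq:lagrange} equals $tx'(t)/(x-\beta)$, and dividing $x-\theta$ by $t$ does not change the left side of \eqref{eq:lambda}. So \eqref{eq:lagrange} says that
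\begin{equation}\label{eq:onepoint}
\varepsilon(u_{\alpha\theta})=E_{\theta\alpha}+\sum_\beta E_{\theta\beta}\,\partial u_{\alpha\beta}.
\end{equation}

\emph{Divisors.} Let $b\in k[x]$ have degree at most $2g$, and put $b_\alpha=[b(\alpha)]$. The points $(x_\alpha(b_\alpha^2t_j),b_\alpha)$ lie on the curve $t_jy^2=f(x)$ and form a Galois-stable set. Let $P_j(b)$ be the class of their sum minus $n\infty$. By \eqref{eq:descent}, its image in $U_j$ is the class of $h_b(t_j)$, where
\[
h_b(\theta)=\prod_\alpha u_{\alpha\theta}(b_\alpha^2t).
\]
Substitutions $t\mapsto[c]t$ commute with $\varepsilon$ and $\partial$. So \eqref{eq:onepoint} shows that, up to a constant term,
\[
\varepsilon(h_b)=E_0\,\partial h_b=\sum_{m\geq0}\big(E_m\ell(h_b)\big)^{2^m}.
\]
By Lemma \ref{lem:squares}, we get $\delta_j(P_j(b))\equiv(1+D_j)\ell(h_b)$ modulo $T^{e-1}U$.

It remains to show that the elements $\lead(\ell(h_b))$ fill out $V$. Write $b^2=cf+r$ in $k[x]$ with $\deg r\leq2g$. Since $b^2$ has derivative zero,
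\[
\lead(\ell(h_b))(\theta)=\sum_\alpha b(\alpha)^2\,\mathrm{Res}_{x=\alpha}\frac{dx}{(x-\theta)f}
=\sum_\alpha\mathrm{Res}_{x=\alpha}\frac{b^2\,dx}{(x-\theta)f}=c(\theta).
\]
Differentiating $b^2=cf+r$ gives $c(\theta)=r'(\theta)/f'(\theta)$. This lies in $V$, because $r'$ is the square of a polynomial of degree less than $g$. The kernel of the additive map $b\mapsto c$ consists of the $b$ of degree at most $g$. So the image has $(\#k)^g$ elements and is the whole of the relevant factor of $V$. We take the $w_i$ to be suitable elements $\ell(h_b)$.
\end{proof}

Let $\cL$ be the $\Omega$-span of $w_1,\dots,w_\rho$. It is a direct summand of $U$ with $\lead(\cL)=V$.

\section{Comparing two isotropic modules}\label{s:global}

In this section we assume that $f$ is exceptional. We choose $j_0$ so that $J_j(K_j)$ is infinite for infinitely many admissible $j$, and write $\mathcal J$ for the set of these $j$.

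\subsection{The global module}\label{ss:N}

Let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $2$, $\infty$ and the discriminant of $f$. Let $T_2J$ be the Tate module, and put
\[
\Hg=\HH^1(G_S,T_2J\otimes\Lambda),\qquad\Hl=\bigoplus_{v\mid2}\HH^1(K_v,T_2J\otimes\Lambda).
\]
By Shapiro's lemma these are the inverse limits, under corestriction, of the cohomology groups of $T_2J$ over the fields $K_j$. They are finitely generated over $\Lambda$, as are the corresponding groups $\HH^2$. By local duality the local $\HH^2$ is even finitely generated over $\Z_2$. See \cite[Chapter 8]{Nek} for these facts.

Let $\mathbf N\subset\Hl$ consist of the elements having a multiple by a nonzero element of $\Lambda$ in $\loc(\Hg)$. Reduction modulo $2$ gives a map $\Hl\to\varprojlim H_j\to U$. Let $N$ be the smallest direct summand of $U$ containing the image of $\mathbf N$.

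\begin{proposition}\label{prop:global}
The module $N$ is isotropic. There is an integer $c$ such that for every large $j\in\mathcal J$, some primitive $p_j\in\cL$ satisfies
\begin{equation}\label{eq:meet}
T^c(p_j+D_jp_j)\in N+T^eU .
\end{equation}
\end{proposition}
\begin{proof}
The Tate pairings at the primes above $2$ give a $\Lambda$-valued sesquilinear pairing on $\Hl$, which reduces to $\langle\,,\,\rangle$. At any other place of $K_j$ the group $\HH^1$ of $T_2J$ is finite. So global reciprocity shows that $\loc(\Hg)$ is isotropic. Since $\Lambda$ and $\Omega$ are domains, $\mathbf N$ and $N$ are isotropic too.

Let $\Phi_j=\gamma^e+1$ and $\Lambda_j=\Lambda/\Phi_j$. This is a discrete valuation ring with uniformizer $T$, and $\Lambda_j/2=\Omega/T^e$. The representation $T_2J\otimes\Lambda_j$ is induced from $T_2J_j$. The Kummer map identifies the pro-$2$ completion of
\[
J_j(K_j\otimes\Q_2)=\{P\in J(K_{j+1}\otimes\Q_2)\mid\gamma^eP=-P\}
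\]
with a $\Lambda_j$-submodule $M_j$ of $\bigoplus_{v\mid2}\HH^1(K_v,T_2J\otimes\Lambda_j)$, of rank $\rho$. On $M_j$, reduction modulo $2$ induces $\delta_j$. The image under $\delta_j$ of the torsion of $M_j$ is a submodule of order at most $2^\omega$, so it is divisible by $T$ when $e>\omega$. By Proposition \ref{prop:local}, the $\delta_j(P_{j,i})$ are independent modulo $T$. So for large $j$ the $P_{j,i}$ form a basis of $M_j$ modulo torsion.

Let $j\in\mathcal J$ be large. A point of infinite order in $J_j(K_j)$ has non-torsion image in $M_j$. So there is a combination $P=\sum\lambda_iP_{j,i}$, with some $\lambda_i$ a unit, such that a nonzero integer multiple of $P$ comes from $\HH^1(G_S,T_2J\otimes\Lambda_j)$. We use the exact sequences
\[
0\to\HH^1(T_2J\otimes\Lambda)/\Phi_j\to\HH^1(T_2J\otimes\Lambda_j)\to\HH^2(T_2J\otimes\Lambda)[\Phi_j]\to0 .
\]
In the global sequence the last term is finite for large $j$. So a nonzero integer multiple of $P$ comes from $\Hg$. In the local sequence the last term lies, for large $j$, in the $\Z_2$-torsion of $\HH^2$, which is killed by a fixed power $T^{c_1}$. So $T^{c_1}P$ is the image of some $y\in\Hl$.

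Put $Y=\Hl/\mathbf N$. The class of $y$ in $Y/\Phi_jY$ is $\Z_2$-torsion. Now $Y$ is torsion-free, so it embeds in a free $\Lambda$-module with finite cokernel $Z$. The $\Z_2$-torsion of $Y/\Phi_jY$ is then isomorphic to $Z[\Phi_j]$, and is killed by a fixed power $T^{c_2}$. Hence $T^{c_1+c_2}P$ is the image of an element of $\mathbf N$. Reduce modulo $2$, and take $c=c_1+c_2+1$ and $p_j=\sum\lambda_iw_i$, where the classes of the $\lambda_i$ modulo $2$ are lifted to $\Omega$.
\end{proof}

\subsection{An isotropic vector}

\begin{proposition}\label{prop:key}
There is a primitive $w\in N\cap\cL$ with $\lead(w)\in\cK_f$. In particular $\cK_f\neq0$.
\end{proposition}
\begin{proof}
For $w,w'\in\cL$ put $B_m(w,w')=\langle E_mw,w'\rangle$. Define a decreasing chain of direct summands of $\cL$ by
\[
W_{-1}=\cL,\qquad W_0=N\cap\cL,\qquad W_{m+1}=\{w\in W_m\mid B_m(w,W_m)=0\}\quad(m\geq0).
\]
None of these objects depends on $j$. Put $e_m=e/2^{m+1}$, so that $\mu_{j,m}$ has order $e-e_m$ by \eqref{eq:mu}. Below, $O(1)$ is a quantity bounded independently of $j$.

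The image of the local descent map in $H_j$ is isotropic and $\Gamma$-stable. By Lemma \ref{lem:pairing} and Proposition \ref{prop:local},
\[
\langle w+D_jw,\,w'+D_jw'\rangle\equiv0\pmod{T^{e-2}}\qquad(w,w'\in\cL).
\]
Since $D_j$ is divisible by $T^{e/2}$, letting $j\to\infty$ shows that $\cL$ is isotropic. The congruence then becomes
\[
\sum_{i<j}\mu_{j,i}B_i(w,w')+\sum_{i<j}\big(\mu_{j,i}B_i(w',w)\big)^*\equiv0\pmod{T^{e-2}} .
\]
If $w,w'\in W_m$, the terms with $i<m$ vanish. If moreover $B_m(w,w')=0$, then $B_m(w',w)$ is divisible by $T^{e_{m+1}}$ for all large admissible $j$, and so it is zero. Thus
\begin{equation}\label{eq:radical}
B_m(W_{m+1},W_m)=B_m(W_m,W_{m+1})=0\qquad(m\geq0).
\end{equation}

Now let $j\in\mathcal J$ be large. Pair \eqref{eq:meet} with $w'\in W_0$. As $N$ and $\cL$ are both isotropic, we obtain
\begin{equation}\label{eq:orthogonal}
\sum_{l<j}\mu_{j,l}B_l(p_j,w')\equiv0\pmod{T^{e-c}} .
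\end{equation}
We claim that for each fixed $m\geq0$,
\begin{equation}\label{eq:claim}
p_j\in W_m+\sum_{i=0}^mT^{e_i-O(1)}W_{i-1}.
\end{equation}
For $m=0$, \eqref{eq:meet} shows that the image of $p_j$ in $U/N$ is divisible by $T^{e_0}$. The claim follows because $\cL/W_0\to U/N$ is a fixed injection of free modules.

Suppose that the claim holds for $m$. Write $p_j=p+\sum_ir_i$ with $p\in W_m$ and $r_i\in T^{e_i-O(1)}W_{i-1}$, and let $w'\in W_m$. By \eqref{eq:radical} we have $B_l(r_i,w')=0$ for $l<i$. So the contribution of $r_i$ to \eqref{eq:orthogonal} has order at least $(e-e_i)+e_i-O(1)=e-O(1)$. Likewise $B_l(p,w')=0$ for $l<m$. Dividing \eqref{eq:orthogonal} by $\mu_{j,m}$, we find that $B_m(p,w')$ has order at least
\[
e_m-e_{m+1}-O(1)=e_{m+1}-O(1).
\]
Pairing by $B_m$ against a basis of $W_m$ is a fixed injection of $W_m/W_{m+1}$ into a free module. Hence $p\in W_{m+1}+T^{e_{m+1}-O(1)}W_m$, which proves the claim for $m+1$.

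Since $p_j$ is primitive and $j$ can be taken arbitrarily large, \eqref{eq:claim} shows that every $W_m$ is nonzero. The chain is eventually constant, so some primitive $w$ lies in all the $W_m$. Then $B_m(w,w)=0$ for all $m$. Let $v=\lead(w)\in V\setminus\{0\}$. Part 1 of Lemma \ref{lem:pairing} gives $\Tr(vE_mv)=0$ for all $m$. By Part 3 of Proposition \ref{prop:local}, and because squaring has finite order on $\kappa$, we have $v\in\cK_f$.
\end{proof}

\subsection{A consequence over $\Q$}

Suppose that $K=\Q$. Let $\cA(f)\subset\HH^1(\Q_2,J[2])$ be the set of classes whose image in $U_0$ has the form $1+2v^{2^i}$ with $v\in\cK_f$ and $i\geq0$. Squaring has order at most $n^\omega$ on $\kappa$, so
\begin{equation}\label{eq:sizeA}
\#\cA(f)\leq(4n)^\omega\,\#\cK_f .
\end{equation}
We call $\alpha\in\HH^1(\Q,J[2])$ \emph{special} if it has even valuation at all primes of $L_\Q$ not above $2$, its real component lies in $\delta(J(\R))$, and its $2$-adic component lies in $\cA(f)$.

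\begin{corollary}\label{cor:special}
If $K=\Q$ and $f$ is exceptional, then there is a nontrivial special class.
\end{corollary}
\begin{proof}
The real place splits completely in the tower, so $\HH^1(\R,J[2]\otimes\Omega)=\HH^1(\R,J[2])\otimes\Omega$. Let $\mathbf S\subset\HH^1(G_S,J[2]\otimes\Omega)$ consist of the classes whose real component lies in $\delta(J(\R))\otimes\Omega$. The image of $\HH^1(\R,T_2J)$ in $\HH^1(\R,J[2])$ is $\delta(J(\R))$, so $\Hg/2$ embeds in $\mathbf S$.

Let $w$ be as in Proposition \ref{prop:key}. We claim that some nonzero $z\in\mathbf S$ maps into $\Omega w\subset U$. This is clear unless $\mathbf S\to U$ is injective, in which case $\Hg/2\to\Hl/2$ is injective too. The module $\Hl$ has no $2$-torsion, since $\HH^0(\Q_2,J[2]\otimes\Omega)=0$. So in a relation $\lambda y=\loc(z)$ with $y\in\mathbf N$ and $z\in\Hg$, we can cancel any factor $2$ of $\lambda$. It follows that $T^aw$ is the image of an element of $\Hg/2$ for some $a$, which proves the claim.

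Write $z=(z_j)$ as a norm-compatible system. If $z_0$ is trivial, then $z=Tz'$ for some $z'\in\HH^1(G_S,J[2]\otimes\Omega)$. The class $z'$ again lies in $\mathbf S$ and maps into $\Omega w$. As $\mathbf S$ is finitely generated, we may assume that $z_0$ is nontrivial. Its $2$-adic component lies in $\cA(f)$ by Lemma \ref{lem:squares}. Finally, $z_0$ is a norm from every layer modulo squares, and the residue degrees of odd primes become even in the tower. So $z_0$ has even valuation at all odd primes.
\end{proof}

\section{Counting}\label{s:counting}

In this section $K=\Q$ and $g\geq2$. Put $d=n(n+1)/2$, so that there are asymptotically $2^nX^d$ monic polynomials of degree $n$ and height less than $X$. Densities are taken among all of these, and $\Delta$ denotes the discriminant. Our goal is the following estimate.

\begin{proposition}\label{prop:count}
Let $Z>0$. The set of irreducible $f\in\mathcal F_g$ that satisfy $\#\cA(f)\leq Z$ and have a nontrivial special class has upper density at most $2^{1-g}Z$.
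\end{proposition}

\subsection{Orbits and measures}

We use the parametrization of \cite{BG}, allowing an arbitrary quadratic space. Let $k$ be a field of characteristic zero and let $f\in k[x]$ be monic and separable of degree $n$. A class $\alpha\in\HH^1(k,J[2])$ defines a quadratic space
\[
Q_\alpha=\big(L_k,\ \Tr_{L_k/k}(\alpha uu'/f'(\theta))\big)
\]
of determinant $(-1)^g$, on which $\theta$ is self-adjoint. Let $Q$ be any quadratic space of this dimension and determinant. Put $G=\SO(Q)$ and let $\cV$ be the $d$-dimensional space of self-adjoint operators on $Q$. An operator with characteristic polynomial $f$ makes $Q$ a free $L_k$-module of rank one, and $\mathrm O(Q)=G\times\{\pm1\}$. So the $G(k)$-orbits of such operators correspond to the classes $\alpha$ with $Q_\alpha\simeq Q$, and the stabilizers are isomorphic to $J(k)[2]$.

\begin{lemma}\label{lem:trivial}
Let $\tau\in\cV(k)$ have irreducible characteristic polynomial. If $Y\subset Q$ has dimension $g$ and $Y+\tau Y\subset Y^\perp$, then the class $\alpha$ of $\tau$ is trivial.
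\end{lemma}
\begin{proof}
Since $Y^\perp/Y$ is a line, the requirement $\tau u,\dots,\tau^{g-1}u\in Y$ imposes at most $g-1$ linear conditions on $u\in Y$. A nonzero solution satisfies $\Tr_{L_k/k}(\alpha u^2\theta^i/f'(\theta))=0$ for $0\leq i\leq n-2$. Hence $\alpha u^2\in k^\times$. This element has square norm and $n$ is odd, so it is a square.
\end{proof}

Now let $Q$ be defined over $\Q$. Fix invariant top-degree differential forms over $\Q$ on $G$ and $\cV$, and use the standard measure $df$ on monic polynomials. There is a constant $c_Q\in\Q^\times$ such that for every place $v$ and every integrable function $\Phi$,
\begin{equation}\label{eq:jacobian}
\int_{\cV(\Q_v)}\Phi=|c_Q|_v\int\ \sum_{\alpha:\,Q_\alpha\simeq Q\otimes\Q_v}\frac1{\#J(\Q_v)[2]}\int_{G(\Q_v)}\Phi(h^{-1}\tau_\alpha)\,dh\,df ,
\end{equation}
where $\tau_\alpha$ lies in the orbit of $\alpha$. Indeed, the Jacobian factor is a $G$-invariant unit on $\{\Delta\neq0\}$, hence a constant times a power of $\Delta$. It is homogeneous of degree $d-(1+\dots+n)=0$, so it is constant.

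\subsection{Cutting off the cusp}

Let $\cV(\Q)^*$ be the set of operators with irreducible characteristic polynomial and nontrivial class. Let $\Phi=\Phi_\infty\Phi_{\mathrm{fin}}\geq0$ be a compactly supported function on $\cV(\Ad)$, with $\Phi_\infty$ continuous and $\Phi_{\mathrm{fin}}$ locally constant. Put $\Phi^X(\tau)=\Phi_\infty(\tau/X)\Phi_{\mathrm{fin}}(\tau)$.

\begin{lemma}\label{lem:cusp}
We have
\[
\limsup_{X\to\infty}X^{-d}\sum_{\tau\in G(\Q)\backslash\cV(\Q)^*}\int_{G(\Ad)}\Phi^X(h^{-1}\tau)\,dh\leq2\int_{\cV(\Ad)}\Phi .
\]
\end{lemma}
\begin{proof}
The stabilizers in $G(\Q)$ are trivial. So the expression on the left is the integral over $G(\Q)\backslash G(\Ad)$ of
\[
S_X(h)=X^{-d}\sum_{\tau\in\cV(\Q)^*}\Phi^X(h^{-1}\tau).
\]
Extending the sum to all of $\cV(\Q)$ gives a Riemann sum, which tends to $\int\Phi$ uniformly for $h$ in a compact set. The Tamagawa number of $G$ is $2$. It therefore suffices to bound $S_X$ on a Siegel set by an integrable function independent of $X$.

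Let $r$ be the Witt index of $Q$. Choose a basis $y_1,\dots,y_n$ in which $y_i,y_{n+1-i}$ are mutually orthogonal hyperbolic pairs for $i\leq r$, and the other vectors span their orthogonal complement. Consider the real diagonal matrices $a$ with $a_1\geq\dots\geq a_r\geq1$, with $a_i=1$ for $r<i\leq n-r$, and with $a_{n+1-i}=a_i^{-1}$. By reduction theory, $G(\Q)\backslash G(\Ad)$ is covered by the elements $ak$ with $k$ in a fixed compact set, and the relevant measure on the $a$ is
\[
\nu(a)^{-1}d^\times a,\qquad\nu(a)=\prod_{i<j}\max(a_ia_j,1).
\]

If $\tau$ contributes to $S_X(ak)$, then its coordinates $\tau_{ij}=(\tau y_i,y_j)$ lie in a fixed lattice and satisfy $\tau_{ij}\ll X/(a_ia_j)$. For $l\leq r$, the $\tau_{ij}$ with $i\leq l$ and $j\leq n-l$ are not all zero, since otherwise $\tau$ would preserve the span of $y_1,\dots,y_l$. If $r=g$, the $\tau_{ij}$ with $i,j\leq g$ are not all zero, by Lemma \ref{lem:trivial}. So for a suitable constant multiple $Y$ of $X$, we can write $a_i=Y^{u_i}$ with
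\[
0\leq u_i-u_{i+1}\leq1,\qquad u_g\leq\tfrac12,\qquad u_{n+1-i}=-u_i .
\]
Counting lattice points in a box gives $S_X(ak)\nu(a)^{-1}\ll Y^{R_1+\dots+R_n}$, where
\[
R_i=(2u_i-1)^+-\sum_{j>i}\min\big((u_i+u_j)^+,1\big)
\]
and $s^+=\max(s,0)$.

Clearly $R_i\leq0$ for $i>g$. For $i\leq g$ and $i<j\leq n-i$ we have $\min(u_i+u_j,1)\geq u_j-u_{j+1}$. The right sides add up to $u_{i+1}+u_i\geq(2u_i-1)^+$, so again $R_i\leq0$. For $i=1$ we can do better:
\begin{itemize}
\item If $u_1\leq\frac12$, the term $j=g+1$ gives $R_1\leq-u_1$.
\item If $\frac12<u_1<1$, the terms $j=g$ and $j=g+1$ give $R_1\leq-1$.
\item If $u_1\geq1$, the term $j=g+1$ exceeds the bound used above by $1-u_g$, so $R_1\leq-\frac12$.
\end{itemize}
Since $u_1\leq g$, we have $R_1\leq-u_1/(2g)$ in all cases. Hence $S_X(ak)\nu(a)^{-1}\ll a_1^{-1/(2g)}$, which is integrable.
\end{proof}

\subsection{The proof of Proposition \ref{prop:count}}

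We use the following consequence of the tail estimates of Bhargava, Shankar and Wang \cite[Theorem 1.5]{BSW}: the upper density of the $f$ such that $p^2\mid\Delta(f)$ for some prime $p>M$ tends to $0$ as $M\to\infty$. Put $f_X(x)=X^{-n}f(Xx)$. After discarding a set of arbitrarily small upper density, we may restrict to the $f$ with $f_X\in\Sigma_\infty$ and $f\in\Sigma_p$ for all $p$, where:
\begin{itemize}
\item $\Sigma_\infty$ is a compact set of separable real polynomials of height less than $1$;
\item $\Sigma_2$ is defined by the congruence conditions $2\nmid\Delta$ and $\#\cA(f)\leq Z$;
\item for odd $p$, $\Sigma_p$ is a compact open set of separable polynomials over $\Z_p$, equal to $\{p^2\nmid\Delta\}$ when $p>M$.
\end{itemize}

The sets $\HH^1(\Q_v,J[2])$ form a finite covering of the space of separable monic polynomials over $\Q_v$, and the local conditions defining special classes are open and closed in it. Let $\psi_p(f,\alpha)$ be the indicator function of the pairs with $f\in\Sigma_p$ that satisfy the condition at $p$. Define $\psi_\infty$ in the same way, but using a continuous cutoff with values in $[0,1]$ that equals $1$ on $\Sigma_\infty$ and has compact support in $\{\height<1,\ \Delta\neq0\}$. Put
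\[
m_v=\int\sum_\alpha\frac{\psi_v(f,\alpha)}{\#J(\Q_v)[2]}\,df .
\]
Then $m_2\leq Z$. We have $m_\infty\leq2^{n-g}$, because $\#J(\R)/2J(\R)=2^{-g}\#J(\R)[2]$. If $p$ is odd and $f$ has $s$ irreducible factors over $\Q_p$, then there are $2^{s-1}=\#J(\Q_p)[2]$ unit square classes of square norm, so $m_p\leq1$.

Let $\alpha$ be special and let $p>M$. The order $\Z_p[\theta]$ is maximal, so $\alpha$ is represented by one of its units. Thus $Q_\alpha\otimes\Q_p$ contains a self-dual lattice stable under $\theta$. By the Hasse--Minkowski theorem only finitely many spaces $Q=Q_\alpha$ occur, and each is determined by its completions at the set $S$ consisting of $\infty$ and the primes up to $M$. Fix one such $Q$, and let $m_v(Q)$ be the part of $m_v$ coming from classes with $Q_\alpha\simeq Q\otimes\Q_v$.

Fix a lattice in $Q$ and a large $M'\geq M$. For $v=\infty$ or $v\leq M'$, choose a compactly supported $\Phi_v\geq0$ on $\cV(\Q_v)$ whose orbital integrals are given by $\psi_v$. To construct it, start with a function supported in $\{\Delta\neq0\}$ whose orbital integrals are positive on the support of $\psi_v$, and multiply it by the ratio of $\psi_v$ to these integrals. By \eqref{eq:jacobian} we have $\int\Phi_v=|c_Q|_vm_v(Q)$.

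For $p>M'$, let $\Phi_p$ be the indicator function of $\cV(\Z_p)$ divided by $\vol(G(\Z_p))$. All self-dual lattices in $Q\otimes\Q_p$ are conjugate under $G(\Q_p)$. So the orbits we are counting meet $\cV(\Z_p)$, and their orbital integrals at $p$ are at least $1$.

Apply Lemma \ref{lem:cusp} to $\prod_v\Phi_v$ and let $M'\to\infty$. Then $\prod_{p>M'}\vol(G(\Z_p))\to1$, and the factors $|c_Q|_v$ cancel by the product formula. So the number of pairs $(f,\alpha)$ that belong to $Q$ is at most
\[
\Big(2\prod_{v\in S}m_v(Q)+o(1)\Big)X^d .
\]
The sum over $Q$ of $\prod_{v\in S}m_v(Q)$ is at most $\prod_{v\in S}m_v\leq2^{n-g}Z$. Dividing by $2^nX^d$ completes the proof. \qed

\section{Proof of the main theorems}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
If $\cK_f=0$, then also $\cK_{f^-}=0$. By Proposition \ref{prop:key} neither $f$ nor $f^-$ is exceptional, and Lemma \ref{lem:reduction} applies.
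\end{proof}

For Theorem \ref{thm:density} we need to know that $\cA(f)$ is usually small.

\begin{lemma}\label{lem:small}
The proportion of $f\in\mathcal F_g$ with $\#\cA(f)\leq2^{\,g-g^{2/3}/4}$ tends to $1$ as $g\to\infty$.
\end{lemma}
\begin{proof}
Let $\bar f\in\F_2[x]$ be a uniformly random monic polynomial of degree $n$. Then $\bar f'=P^2$, where $P$ is uniformly random and monic of degree $g$. Let $P_2^2$ be the largest square dividing $P$. The expected number of distinct irreducible factors of $\bar f$ is $O(\log g)$, and $\deg P_2>i$ with probability at most $2^{-i}$. So with probability tending to $1$ we have
\[
\omega\leq g^{1/4},\qquad\deg P_2\leq g^{1/2}.
\]
This remains true after conditioning on $\bar f$ being separable, an event of probability $1/2$. Fix such an $\bar f$.

Write $F$ for squaring on $\kappa$. An element of $V\cap FV$ corresponds to a congruence $q_1P\equiv q_2^2\pmod{\bar f}$ with $\deg q_1,\deg q_2<g$. Both sides have degree less than $n$, so they are equal and $P/P_2$ divides $q_2$. Hence $\dim(V\cap FV)\leq\deg P_2\leq g^{1/2}$.

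Since $f''$ is divisible by $2$, replacing $f$ by $f+2r$ with $\deg r<n$ changes $\eta$ by $r'(\theta)/f'(\theta)$. So as $f$ runs over the lifts of $\bar f$ modulo $4$, the element $\eta$ is uniformly distributed in a coset of $V$, which has $2^g$ elements. Put $D=\lfloor g^{2/3}\rfloor$. A nonzero polynomial in $F$ of degree at most $D$ kills at most $2^{D\omega}$ elements of $\kappa$, and $D\omega+D+1=o(g)$. So with probability tending to $1$, no such polynomial kills $\eta$.

In that case the Frobenius conjugates of $\eta+\eta^2$ span a space of dimension at least $D$. This space is orthogonal to $\cK_f+F\cK_f$ for the trace form, so
\[
2\dim\cK_f-g^{1/2}\leq\dim(\cK_f+F\cK_f)\leq n-D .
\]
The lemma now follows from \eqref{eq:sizeA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:density}]
Reducible polynomials have density zero. By Lemma \ref{lem:small}, Corollary \ref{cor:special} and Proposition \ref{prop:count}, the exceptional $f\in\mathcal F_g$ have upper density at most $o(1)+2^{1-g^{2/3}/4}$, which tends to $0$ as $g\to\infty$. The involution $f\mapsto f^-$ preserves $\mathcal F_g$ and the height. Lemma \ref{lem:reduction} completes the proof.
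\end{proof}

\section{Applications}\label{s:applications}

The following proposition contains Corollary \ref{cor:example}.

\begin{proposition}\label{prop:example}
Let $n$ be a prime modulo which $2$ is a primitive root. Suppose that $2$ is inert in $K$ and that $[K:\Q]$ is prime to $n-1$. Let $a\in\cO_K$ generate a normal basis of $k=\cO_K/2$. If $f\equiv x^n+2ax+1\pmod4$, then $\cK_f=0$, so $J(K(\mu_{2^\infty}))$ is finitely generated.
\end{proposition}
\begin{proof}
Modulo $4$ we have $\theta f'(\theta)\equiv-n$ and $\theta^n\equiv-(1+2a\theta)$. So $f'(\theta)$ is congruent to a square times $n(1+2a\theta)$, and $\eta\in a\theta+\F_2$. In $\kappa$ we have $\theta^n=1$ and $f'(\theta)=\theta^{-1}$. Thus $V$ consists of the elements $v=\sum_{i=0}^{n-1}v_i\theta^i$ with $v_i\in k$ and $v_i=0$ for even $i$.

If $v\in\cK_f$, then the quantity
\[
\Tr(a\theta v^{2^m})=\Tr_{k/\F_2}\big(a\,v_{i(m)}^{2^m}\big),\qquad i(m)\equiv-2^{-m}\pmod n,
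\]
is independent of $m$. It vanishes for $m=0$, because $i(0)=n-1$ is even. For each $i\neq0$, the $m$ with $i(m)=i$ form a residue class modulo $n-1$, so they take every value modulo $[K:\Q]$. Hence $v_i$ is orthogonal to all conjugates of $a$, and $v_i=0$.
\end{proof}

Finally, we record the consequence for the conjecture of Parshin and Zarhin.

\begin{corollary}\label{cor:points}
If $g\geq2$ and $\cK_f=0$, then $C(K(\mu_{2^\infty}))$ is finite. The same conclusion holds for every $f$ with $g\geq2$ counted in the numerator in Theorem \ref{thm:density}.
\end{corollary}
\begin{proof}
By finite generation, $J(K(\mu_{2^\infty}))=J(K(\zeta_j))$ for some $j$. Embedding $C$ in $J$ by the point at infinity gives $C(K(\mu_{2^\infty}))=C(K(\zeta_j))$, which is finite by Faltings' theorem.
\end{proof}

\end{document}
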